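# Low Rank Matrix Completion under an Arbitrary Sampling Distribution

Claude

*Autonomous unpublished manuscript*

**Abstract.** A matrix of fixed rank with $d$ rows and columns in total can be estimated from $n$ noisy entries at the rate $d/n$, up to logarithms. The efficient estimators known to attain this rate require sampling that is close to uniform or to a product distribution. Under arbitrary sampling, convex methods are only known to attain $\sqrt{d/n}$, and they need a large margin when only signs are observed. We remove every assumption on the sampling distribution, which is unknown and may depend on the matrix. For exponential family noise, we obtain Kullback-Leibler error $d^{1+o(1)}/n$ outside a set of entries of vanishing sampling probability, in time $\exp(d^{o(1)})$. For noiseless signs with inverse polynomial margin, or exact polynomially bounded integer entries, we obtain prediction error $\tilde{\mathcal O}(d^{1+\eta}/n)$ in quasi-polynomial time, for every fixed $\eta>0$. These rates are minimax optimal up to the factors $d^{o(1)}$ and $\tilde{\mathcal O}(d^\eta)$.

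## 1 Introduction

In collaborative filtering, the observed entries of a matrix are chosen by the users. Some entries are far more likely to be seen than others, many can never be seen, and the chance of seeing an entry depends on its value. This paper asks what can be computed in that situation.

Let $\bar X$ be an $m_1\times m_2$ matrix of rank at most $r$, and let $d=m_1+m_2$. We observe $(Y_e,\omega_e)_{e=1}^n$, where the positions $\omega_e$ are i.i.d. with law $\Pi$ and the law of $Y_e$ is determined by $\bar X_{\omega_e}$. For additive noise, nuclear norm penalization attains a squared error per entry of order
$$
\frac{rd\log d}{n} \tag{1}
$$
(Koltchinskii et al., 2011; Negahban and Wainwright, 2012; Klopp, 2014). After the work of Davenport et al. (2014) on binary data, Lafond (2015) proved (1) for exponential families, with a lower bound that matches up to the logarithm.

These results require $\Pi$ to be comparable to a uniform or product distribution. Lafond, for instance, assumes $\Pi(i,j)\ge1/(\mu_0m_1m_2)$ for every entry and loses a factor $\mu_0^2$. A lower bound on all sampling probabilities is also needed in the semi-random model (Cheng and Ge, 2018). Uniform sampling underlies the optimal exact recovery theorems of Hariri (2026) and Yan et al. (2026). It also underlies the result closest in form to ours, that of Kelner et al. (2023), who complete 99% of the rows and columns of any low rank matrix from $rd^{1+o(1)}$ entries.

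For arbitrary $\Pi$, the error has to be measured under $\Pi$, and two approaches are known.

- Rank constrained empirical risk minimization generalizes from about $rd$ samples, even if only signs are observed (Srebro et al., 2004). However, fitting a matrix of fixed rank is NP-hard (Peeters, 1996), and exhaustive search is exponential in $d$.
- Max-norm regularization runs in polynomial time, but its guarantee under noise is of order $\sqrt{rd/n}$ (Srebro and Shraibman, 2005; Foygel and Srebro, 2011; Cai and Zhou, 2016; Hazan et al., 2023). For signs, its guarantee needs about $\gamma^2rd$ samples, where $\gamma$ is the ratio of the largest entry to the margin. This exceeds the size of the matrix once $\gamma\ge\sqrt d$.

We show that nearly optimal rates can be reached for every $\Pi$ at a cost far below exhaustive search. Theorem 1 gives the rate $d^{1+o(1)}/n$ for exponential family noise, at all entries outside a set of $\Pi$-probability $o(1)$. Theorem 2 learns the signs, or the exact integer entries, of a matrix of fixed rank from $\tilde{\mathcal O}(d^{1+\eta})$ samples in quasi-polynomial time. Neither theorem assumes incoherence or randomness of $\bar X$. To our knowledge, neither guarantee was known in time $\exp(d^{o(1)})$.

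The results have three limits. The algorithms are not polynomial. Theorem 1 bounds a quantile of the error under $\Pi$, and does not give the fast rate for its mean. The estimates are assembled from many low rank pieces and need not have low rank themselves.

The main difficulty is that $\Pi$ may be concentrated on pairs whose latent vectors are almost orthogonal. The signal is then much smaller than the factors that produce it. We cut the graph of observations into pieces with few large eigenvalues. On each piece we magnify the latent space repeatedly, in a different way at every row and column. The spectral bound allows all these magnifications to be specified by one short string, which we enumerate.

Several ingredients have earlier sources. The decomposition combines the density argument of Erdős and Simonovits (1970) and Tomon (2024) with the random walks of Arora et al. (2010). Eigenspace enumeration comes from that paper and from Kolla (2011). The rescaling in Theorem 2 is a vertex-by-vertex analogue of those of Forster (2002) and Dunagan and Vempala (2004). Theorem 1 uses Scheffé-type tests (Devroye and Lugosi, 2001) and a variant of spectral filtering (Diakonikolas et al., 2016).

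Section 2.1 specifies the model. Sections 2.2 and 2.3 give the upper bounds, and Section 2.4 the lower bound. The theorems are proved in Section 3 and the technical lemmas in the Appendix.

### Notation

We write $[n]=\{1,\dots,n\}$ and $M=m_1\vee m_2$, and assume $1\le r\le m_1\wedge m_2$. The Schatten $s$-norm is $\|\cdot\|_{\sigma,s}$, and $\|\cdot\|_\infty$ is the largest absolute entry. The unmarked norm $\|\cdot\|$ is the Euclidean or Frobenius norm. The length of an interval $I$ is $|I|$. The letter $C$ denotes numerical constants.

Running times count operations on real numbers. Eigendecompositions, and evaluations of the function $G'$ below, are taken to have polynomial cost. Throughout, $\eta\in(0,1/2]$ is a free parameter and
$$
p:=2\left\lceil\frac2\eta\log\frac{34\log(2d)}{\eta}\right\rceil .
$$
For fixed $\eta$, this even integer is of order $\log\log d$.

## 2 Main results

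### 2.1 Model Specification

The positions $\omega_1,\dots,\omega_n$ are i.i.d. with an unknown law $\Pi$ on $[m_1]\times[m_2]$. Given the positions, the observations are independent, with densities
$$
h(y)\exp\big(\bar X_{\omega_e}y-G(\bar X_{\omega_e})\big).
$$
The entries of $\bar X$ lie in a known compact interval $\Theta\subset[-\gamma,\gamma]$ of positive length, interior to the natural parameter space. Thus $Y_e$ has conditional mean $G'(\bar X_{\omega_e})$ and variance $G''(\bar X_{\omega_e})$, which we assume positive. Put $\bar\sigma^2=\sup_\Theta G''$.

The error at an entry is measured by
$$
J(x,x'):=(x-x')\big(G'(x)-G'(x')\big).
$$
This is the sum of the two Kullback-Leibler divergences between the laws with parameters $x$ and $x'$. For an interval $I=[x,x']$ we write $J(I)=J(x,x')$.

### 2.2 Matrix Completion with exponential family noise

We describe the family by one constant.

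**H1.** There is a constant $\kappa\ge1$ such that every interval $I\subset\Theta$ satisfies $|I|\sup_IG''\le\kappa\int_IG''$.

**Remark.** H1 always holds with $\kappa=\sup_\Theta G''/\inf_\Theta G''$, but $\kappa$ can be much smaller. It equals $1$ for Gaussian noise. For binomial and Poisson observations, $|G'''|\le G''$. This gives $\int_IG''\ge(1-e^{-|I|})\sup_IG''$ and hence $\kappa\le1+2\gamma$, although the curvature ratio on $[-\gamma,\gamma]$ is exponential in $\gamma$.

For $\theta\in(0,1)$ and a large enough numerical constant $C_0$, define
$$
\Lambda:=\log\big(nd(2+\gamma\bar\sigma)\big),\qquad
K:=\exp\Big\{C_0\,p\,\big(p+r\log(2r\kappa)+\log(\Lambda/\theta)\big)\Big\}.
$$

**Theorem 1.** *Assume H1 and $n\ge Kd^{1+2\eta}$. There is a randomized estimator $\hat X$, computable in time $e^{K}$, with the following property. For every $\Pi$ and every $\bar X\in\Theta^{m_1\times m_2}$ of rank at most $r$, with probability at least $1-d^{-1}$,*
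$$
\Pi\left\{(i,j):\ J(\hat X_{ij},\bar X_{ij})>\frac{K\,d^{1+2\eta}}{n}\right\}\le\theta .
$$

*Proof.* See Section 3.1. ∎

**Remark.** Fix $r$, and let $\kappa$, $\Lambda$ and $1/\theta$ be at most polylogarithmic in $d$. For fixed $\eta$ we have $K=(\log d)^{\mathcal O(\log\log d)}$, so the running time is slightly above quasi-polynomial. The choice $\eta=1/\log\log d$ gives the rate $d^{1+o(1)}/n$ with $K=d^{o(1)}$. For the same quantile, the max-norm bound and Markov's inequality give order $\theta^{-1}\sqrt{d/n}$. Theorem 1 gains a power of $d$ whenever $n\ge d^{1+c}$ for a fixed $c>0$.

**Remark.** For Gaussian noise of variance $\sigma^2$, the theorem bounds the squared error of the estimated means by $\sigma^2Kd^{1+2\eta}/n$. The size of the entries enters only through $\Lambda$. For logistic and Poisson observations with $\gamma$ polylogarithmic in $d$, the factor $e^{C\gamma}$ of curvature-based bounds does not appear.

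### 2.3 Matrix Completion from signs or exact entries

We now consider noiseless observations. Given known thresholds $t_1<\dots<t_\ell$ in $[-\gamma,\gamma]$, let
$$
\bar Y_{ij}:=\#\{l:\ t_l<\bar X_{ij}\},\qquad Y_e=\bar Y_{\omega_e}.
$$

**H2.** $\gamma\ge1$, $\|\bar X\|_\infty\le\gamma$, and $|\bar X_{ij}-t_l|\ge1/2$ for all $l$ and all $(i,j)$ in the support of $\Pi$.

The single threshold $0$ gives noiseless one-bit completion, with relative margin $1/(2\gamma)$. Half-integer thresholds give exact completion of an integer matrix.

**Theorem 2.** *There is a deterministic algorithm, with running time*
$$
(nd\ell)^C\exp\big\{(2r)^{Cp}\log(2\gamma)\big\},
$$
*whose output $\hat Y$ has the following property. For every $\Pi$ and every $\bar X$ of rank at most $r$ satisfying H2, with probability at least $1-d^{-1}$,*
$$
\Pi\{(i,j):\ \hat Y_{ij}\ne\bar Y_{ij}\}\le C\,\frac{r^6\,d^{1+\eta}\log^3(nd\ell)}{n}.
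$$

*Proof.* See Section 3.2. ∎

**Remark.** For fixed $r$ and $\eta$, the factor $(2r)^{Cp}$ is polylogarithmic in $d$. The algorithm is therefore quasi-polynomial, even for margins as small as $\exp(-(\log d)^{\mathcal O(1)})$. For signs, the error bound does not depend on the margin.

### 2.4 Lower Bound

Discarding a small set of entries does not allow a rate faster than $rM/n$.

**Theorem 3.** *Assume H1 and $J(\Theta)\ge rM/(2n)$. There is a distribution $\Pi$ such that*
$$
\inf_{\hat X}\sup_{\bar X}\ \mathbb P_{\bar X}\left(\Pi\Big\{(i,j):\ J(\hat X_{ij},\bar X_{ij})\ge\frac{rM}{8\kappa n}\Big\}>\frac18\right)\ge\frac17 ,
$$
*where $\hat X$ ranges over estimators with entries in $\Theta$, and $\bar X$ over matrices of rank at most $r$ with entries in $\Theta$.*

*Proof.* See Section 3.3. ∎

**Remark.** Matrices of rank at most $r$ with entries $\pm1$ shatter a set of $rM$ positions. By Ehrenfeucht et al. (1989), the minimax error for signs is thus at least of order $1\wedge(rM/n)$. For fixed rank, Theorem 2 is optimal up to $d^\eta$ and logarithms.

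## 3 Proofs of main results

Choose a basis of the row space among the rows of $\bar X$, with maximal volume. Cramer's rule then gives
$$
\bar X_{ij}=\langle u_i,v_j\rangle,\qquad u_i\in[-1,1]^r,\quad v_j\in[-\gamma,\gamma]^r. \tag{2}
$$

We regard the rows and columns as the $d$ vertices of a bipartite multigraph whose edges are the observations $e\in[n]$. When an edge $e$ is under discussion, $i$ and $j$ denote its row and column, and $X_e=X_{ij}$. For an edge set $E$ and a vertex set $S$, let $E(S)$ be the set of edges of $E$ with both ends in $S$. Edges carry weights $w_e>0$, and $w(E)$ is the total weight of $E$.

A *piece* $(U,E)$ consists of a vertex set $U$ and a nonempty set $E$ of edges inside $U$. For $z\in U$, put
$$
D_z:=\sum_{e\in E,\ e\ni z}w_e+\frac{2w(E)}{|U|},\qquad \mu(z):=\frac{D_z}{4w(E)} .
$$
Then $\mu$ is a probability measure and $\mu(z)\ge1/(2|U|)$. The edges meeting a set $S$ have total weight at most $4\mu(S)w(E)$.

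For $\phi\in\mathbb R^E$ and $\psi\in[-1,1]^U$, define a symmetric matrix and a vector by
$$
N[\phi]_{zz'}:=\sum_{e\in E\text{ joining }z,z'}\frac{w_e\phi_e}{\sqrt{D_zD_{z'}}},\qquad
s[\phi,\psi]_z:=\sum_{z'}\ \sum_{e\in E\text{ joining }z,z'}w_e\phi_e\psi_{z'} .
$$
The vector $x=(\sqrt{\mu(z)}\psi_z)_z$ has norm at most one. A direct computation and the Cauchy-Schwarz inequality give
$$
s[\phi,\psi]_z=4w(E)\sqrt{\mu(z)}\,(N[\phi]x)_z,\qquad \|s[\phi,\psi]\|_1\le4w(E)\|N[\phi]\|_{\sigma,\infty}. \tag{3}
$$
The piece is *regular* if $\|N[\phi]\|_{\sigma,p}\le3\|\phi\|_\infty$ for all $\phi$. We write $W_S$ for the principal submatrix of $W$ on $S$. Passing to a principal submatrix does not increase a Schatten norm.

Both upper bounds use the next two lemmas, which are proved in Appendix A.

**Lemma 4 (decomposition).** *Let $\theta_0\in(0,1)$. In polynomial time one can find vertex sets $U_1,U_2,\dots$ with the following properties. Assign each position $(i,j)$ to the first $U_a$ that contains $i$ and $j$, if there is one, and let $E_a$ be the set of edges assigned to $U_a$. Then every $(U_a,E_a)$ is regular, the unassigned edges weigh at most $\theta_0w([n])$, and*
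$$
\frac{w(E_a)}{|U_a|}\ge\frac{\theta_0\,w([n])}{d^{1+\eta}},\qquad\sum_a|U_a|\le\frac{d^{1+\eta}}{\theta_0}.
$$

**Lemma 5 (enumeration).** *Suppose $\|N[\phi]\|_{\sigma,p}\le20$ and $\lambda\in(0,1)$. One can list at most $\exp\{(C/\lambda)^{2p}\}$ vectors, at polynomial cost each, such that for every $\psi\in[-1,1]^U$ some listed $\hat s$ satisfies $\|\hat s-s[\phi,\psi]\|_1\le\lambda w(E)$.*

The list depends on $\phi$ but not on $\psi$. To *guess* $s[\phi,\psi]$ means to continue the algorithm once for each member of the list. This allows $\psi$ to depend on the unknown matrix.

### 3.1 Proof of Theorem 1

Each vertex holds a finite set of candidates for its latent vector. We shrink these sets until they determine most observed entries to the required accuracy, and then select among the resulting estimates. Lemmas 6–10, used below, are stated at the end of this subsection.

**Preparation.** Extend $G''$ from $\Theta$ to $\mathbb R$ by successive reflections at the endpoints, and extend $G'$ by integration. Then H1 holds on $\mathbb R$ with constant $3\kappa$. Indeed, if an interval contains a full copy of $\Theta$, the full copies fill at least a third of it. Otherwise it consists of at most two segments, and the shorter mirrors part of the longer. We rename $3\kappa$ as $\kappa$, and write $o(I)=\int_IG''$, so that $J(I)=|I|\,o(I)$.

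Set
$$
\theta_0=\frac\theta{40},\quad\zeta=\frac1{26},\quad k_0=\lceil104\kappa\rceil,\quad q=(2rk_0)^r,\quad L=\big\lceil\log_2\big(n(2r\gamma\bar\sigma+1)^2\big)\big\rceil,
$$
$$
\xi=\frac{\theta_0}{10^4L^2q^54^p},\quad K_0=K^{1/3},\quad\epsilon=\frac{K_0^2d^{1+2\eta}}n,\quad\epsilon_0=\frac{\sqrt\epsilon}{k_0\bar\sigma},\quad\pi_0=\frac{\theta_0}{8L}.
$$
We have $1/n\le\epsilon\le1$. By the choice of $C_0$, the number $K_0$ exceeds any prescribed fixed power of $(\Lambda/\xi)^{p}$.

Apply Lemma 4 with unit weights, and fix one piece $(U,E)$. Since $2/p\le\eta$, the quantity $D_{\min}=\min_zD_z$ satisfies
$$
\epsilon\,d^{-2/p}D_{\min}\ge2\theta_0K_0^2. \tag{4}
$$
Until the last step of the proof, we condition on the positions.

Let $\Gamma=\lceil r\gamma/\epsilon_0\rceil$ and $\mathcal Z=(\Gamma^{-1}\mathbb Z\cap[-1,1])^r$. The initial candidate sets are $\mathcal C_i=\mathcal Z$ for rows and $\mathcal C_j=\gamma\mathcal Z$ for columns. Round the vectors in (2) to these grids, and call the results the *true vectors*. Their inner products are within $\epsilon_0$ of the entries of $\bar X$.

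For an edge $e$, let $I_e$ be the closed $\epsilon_0$-neighbourhood of the convex hull of
$$
\{\langle u,v\rangle:\ u\in\mathcal C_i,\ v\in\mathcal C_j\}.
$$
Initially $J(I_e)\le(2r\gamma\bar\sigma+1)^2$. The candidate sets only shrink, so $J(I_e)$ never increases.

In the analysis we track a set $\mathcal G$ of *good* vertices, initially $U$. Every good vertex retains its true vector. Hence $\bar X_e\in I_e$ for all $e\in E(\mathcal G)$.

**One round.** The algorithm performs $L$ rounds. Each round draws two batches of edges, one after the other. A batch includes each edge not previously drawn, independently with probability $\pi_0$. All branches of the enumeration share the same batches.

At the start of a round, let $E'$ be the set of undrawn edges with $J(I_e)>\epsilon$. Use Lemma 7 to cover each $\mathcal C_z$ by $q$ cells. For good vertices, let $a_i$ and $b_j$ be the labels of cells that contain the true vectors. Define $I_e(a,b)$ in the same way as $I_e$, using cell $a$ of $\mathcal C_i$ and cell $b$ of $\mathcal C_j$.

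For $e\in E'$ we have $|I_e|>\sqrt\epsilon/\bar\sigma$. Changing one factor of the inner product at a time gives
$$
|I_e(a,b)|\le2|I_e|/k_0+2\epsilon_0\le\zeta|I_e|/\kappa .
$$
Define
$$
m_e(x)=\frac{G'(x)-G'(\min I_e)}{o(I_e)},\qquad H_e(a,b)=m_e\big(I_e(a,b)\big)\subset[0,1].
$$
By Lemma 6(i), $|H_e(a,b)|\le\zeta$.

Let $S_e$ be $(Y_e-G'(\min I_e))/o(I_e)$, clipped to $[-52\kappa/\epsilon,\,52\kappa/\epsilon]$. Put $\tilde S_e=S_e/\pi_0$ if $e$ is in the current batch, and $\tilde S_e=0$ otherwise.

For $e\in E'(\mathcal G)$, the unclipped variable has mean $m_e(\bar X_e)\in H_e(a_i,b_j)$. By Lemma 6(ii), its second moment is at most $1+\kappa/\epsilon\le2\kappa/\epsilon$. Clipping a variable $S$ to an interval containing $[-b,b]$ moves its mean by at most $\mathbb ES^2/b$.

Given the earlier batches and their observations, the variables $\tilde S_e$, $e\in E'(\mathcal G)$, are therefore independent, with means within $\zeta$ of $m_e(\bar X_e)$. Their centered values and their variances are bounded by $V=104\kappa/(\pi_0\epsilon)$. We apply Lemma 10 twice.

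1. *Rows.* Use the first batch and $(\Delta,\alpha,\tau)=(\zeta,0,\xi^2)$. This yields label sets $\mathcal A_i$ and a vertex set $U'$. Replace $\mathcal G$ by $\mathcal G'$. Remove from $E'$ the first batch and all edges not inside $U'$. Let $H'_e(b)$ be the convex hull of $\bigcup_{a\in\mathcal A_i}H_e(a,b)$. On $E'(\mathcal G)$, the interval $H'_e(b_j)$ contains $m_e(\bar X_e)$. Its length is at most $5\zeta$, except on $338q^2\xi^2|E|$ edges.

2. *Columns.* Exchange rows and columns. Use the second batch, the intervals $H'_e(b)$, which do not depend on the row label, and $(\Delta,\alpha,\tau)=(5\zeta,338q^2\xi^2,\xi)$. This yields label sets $\mathcal A_j$ and a vertex set $U''$. Update $\mathcal G$ again.

Now replace each $\mathcal C_z$ by the union of its cells with labels in $\mathcal A_z$. For all but $338q^2\xi|E|$ edges of $E'(\mathcal G\cap U'')$, the image under $m_e$ of the new interval $I_e$ has length at most $13\zeta=1/2$. On these edges, $J(I_e)$ has been at least halved.

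**The list of estimates.** Each branch ends with an estimate $f$, defined by $f_{ij}=\langle\hat u_i,\hat v_j\rangle$ for arbitrary elements $\hat u_i\in\mathcal C_i$ and $\hat v_j\in\mathcal C_j$. Let $R_f$ be the set of undrawn edges for which $J(I_e)\le\epsilon$ at the end of that branch. Retain $f$ only if $|R_f|\ge(1-\theta_0)|E|$. There are at most $e^{K_0}$ branches.

Follow the branch that always takes the first successful output of Lemma 10. By (4), each application fails with conditional probability at most $6q^3d\exp(-\xi^{10}K_0^2)$. In one round, $\mathcal G$ loses measure at most $\xi/4+85q^2\xi$. Thus, throughout,
$$
\mu(U\setminus\mathcal G)\le\beta:=86Lq^2\xi,\qquad\text{and}\qquad4^p\beta\le\theta_0. \tag{5}
$$
Consider the edges that meet a vertex outside the final $\mathcal G$, meet a vertex outside some $U'$ or $U''$, or are exceptional in some column step. Their number is at most
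$$
\big(4\beta+24Lq^34^p\beta+338Lq^2\xi\big)|E|\le\theta_0|E|/2 .
$$
By Hoeffding's inequality, at most $\theta_0|E|/2$ edges are drawn, except with probability $\exp(-\theta_0^2|E|/8)$.

On every other edge, $J(I_e)$ is halved in each round as long as it exceeds $\epsilon$. By the choice of $L$, it ends at most $\epsilon$. The estimate $f^*$ of this branch is therefore retained, and
$$
J(f^*_e,\bar X_e)\le\epsilon\qquad\text{for }e\in R_{f^*}(\mathcal G). \tag{6}
$$

**Selection.** The errors of $f^*$ outside $\mathcal G$ may be large, so we need a robust comparison. Put $\zeta'=\theta_0/10$, $\epsilon'=\kappa\epsilon/\zeta'^2$ and $b=2/(\zeta'\epsilon)$. For retained estimates $f$ and $g$, let
$$
\mathcal D^{f,g}=\{e\in R_f\cap R_g:\ J(f_e,g_e)>\epsilon'\}.
$$
On this set, let $S^{f,g}_e$ be
$$
\frac{Y_e-G'(f_e)}{G'(g_e)-G'(f_e)}
$$
clipped to $[-b,1+b]$. Elsewhere let $S_e^{f,g}=0$. Then $S^{f,g}+S^{g,f}=\mathbf 1_{\mathcal D^{f,g}}$.

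*Accept* $f$ if, for every retained $g$, the filter of Lemma 8 applied to $N[S^{f,g}]$ at level $\theta_0$ deletes a set of measure at most $\theta_0$. Select any accepted estimate. If there is none, use arbitrary grid vectors.

We first show that $f^*$ is accepted. Condition on the batches and their observations. This fixes all the estimates and $\mathcal G$, and leaves the undrawn observations independent.

For $e\in\mathcal D^{f^*,g}(\mathcal G)$, let $I$ be the convex hull of $\bar X_e$, $f_e^*$ and $g_e$, so that $J(I)>\epsilon'$. By (6) and Lemma 6(i),
$$
|G'(\bar X_e)-G'(f^*_e)|\le\zeta'o(I),\qquad\text{and hence}\qquad|G'(g_e)-G'(f_e^*)|\ge o(I)/2 .
$$
Before clipping, $S_e^{f^*,g}$ thus has mean at most $2\zeta'$ in absolute value. By Lemma 6(ii), its variance is at most $4\kappa/\epsilon'\le1/\epsilon$. After clipping, its mean is at most $3\zeta'$ in absolute value.

By regularity, the expectation of $N[S^{f^*,g}]_{\mathcal G}$ has Schatten $p$-norm at most $9\zeta'$. Apply Lemma 9 to the centered part, with $\nu=\zeta'd^{-1/p}$ and $V=5/(\zeta'\epsilon)$. By (4) and a union bound over $g$, we get
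$$
\|N[S^{f^*,g}]_{\mathcal G}\|_{\sigma,p}\le\theta_0\quad\text{for all retained }g,
$$
except with probability $2d\exp(K_0-\theta_0^4K_0^2/C)$. Lemma 8 and (5) now show that $f^*$ is accepted.

Let $g$ be any accepted estimate, and write $\mathcal D=\mathcal D^{f^*,g}$. Let $S$ be the set of vertices surviving the filters for both $(f^*,g)$ and $(g,f^*)$. Then $\mu(U\setminus S)\le2\theta_0$ and $\|N[\mathbf 1_{\mathcal D}]_S\|_{\sigma,p}\le4\theta_0$. Evaluating the quadratic form at $\sqrt\mu\,\mathbf 1_S$ gives $|\mathcal D(S)|/(2|E|)\le4\theta_0$. Hence $|\mathcal D|\le16\theta_0|E|$.

Exclude $\mathcal D$, the edges outside $R_{f^*}\cap R_g$, and the edges outside $E(\mathcal G)$. These number at most $19\theta_0|E|$. On the remaining edges, Lemma 6(iii) gives
$$
J(g_e,\bar X_e)\le4\kappa\epsilon'\le K_0\epsilon=Kd^{1+2\eta}/n. \tag{7}
$$
The failure probabilities for one piece sum to at most $e^{-K_0}$. There are at most $n$ pieces, and $ne^{-K_0}\le1/(2d)$.

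**From the sample to $\Pi$.** At a position assigned to a piece, let $\hat X_{ij}$ be the projection on $\Theta$ of the value $g_{ij}$ selected for that piece. Elsewhere use a fixed point of $\Theta$. Projection preserves (7), so $\hat X$ violates this bound on at most $20\theta_0n=\theta n/2$ observations.

The matrix $\hat X$ is determined by the sets $U_a$ and by one grid vector for each vertex of each set. It therefore belongs to a fixed finite class, whose cardinality has logarithm at most
$$
C\theta_0^{-1}d^{1+\eta}\big(\log d+r\log(2\Gamma+1)\big)\le K_0d^{1+\eta}.
$$
Apply Hoeffding's inequality and a union bound over this class, recalling that $n\ge K_0^3d^{1+2\eta}$. With probability at least $1-1/(2d)$, the $\Pi$-probability of a violation exceeds its empirical frequency by at most $1/K_0\le\theta/2$.

Finally, there are at most $e^{2K_0}$ pairs of branches per piece, and each costs $(nd(2\Gamma+1)^{r^2}K_0)^C$ operations. The total time is at most $e^{CK_0}\le e^K$. ∎

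**Lemma 6.** *Under H1, for intervals $I'\subset I$ with $|I|>0$:*

*(i) $o(I')/o(I)\le\kappa|I'|/|I|$, and $(o(I')/o(I))^2\le\kappa J(I')/J(I)$;*

*(ii) $G''(x)\le\kappa\,o(I)^2/J(I)$ for $x\in I$;*

*(iii) $J(x,x'')\le4\kappa\max\{J(x,x'),J(x',x'')\}$ for any three parameters $x,x',x''$.*

**Lemma 7.** *A finite nonempty set $\mathcal C\subset\mathbb R^r$ can be covered by $(2rk_0)^r$ nonempty subsets, with repetitions allowed, such that the oscillation of every linear form on each subset is at most $1/k_0$ times its oscillation on $\mathcal C$. The cover can be found in time $(2rk_0|\mathcal C|)^{Cr}$.*

**Lemma 8 (filter).** *Given a symmetric matrix $W$ indexed by $U$ and a level $\rho>0$, one can find in polynomial time a set $U'\subset U$ with $\|W_{U'}\|_{\sigma,p}\le2\rho$. Moreover, every set $\mathcal G$ with $\|W_{\mathcal G}\|_{\sigma,p}\le\rho$ satisfies $\mu(U\setminus U')\le4^p\mu(U\setminus\mathcal G)$.*

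**Lemma 9.** *On a piece with unit weights, let $(\phi_e)$ be independent and centered, with $|\phi_e|\le V$ and $\mathbb E\phi_e^2\le V$. For $\nu\in(0,1]$,*
$$
\mathbb P\big(\|N[\phi]\|_{\sigma,\infty}>\nu\big)\le2d\exp\big(-\nu^2D_{\min}/(3V)\big).
$$

**Lemma 10 (elimination).** *Let $(U,E)$ be regular with unit weights, and let $q,\zeta,\xi$ be as above. The input consists of a set $E'\subset E$, closed intervals $H_e(a,b)\subset[0,1]$ for $e\in E'$ and $a,b\in[q]$, numbers $\Delta>0$ and $\tau\ge\xi^3$, and random variables $(\tilde S_e)_{e\in E'}$. In time $\exp(\xi^{-Cp})$, one can compute a set $U'\subset U$ and a list of families $(\mathcal A_i)$ of nonempty subsets of $[q]$, indexed by the rows, with the following property.*

*Suppose that a set $\mathcal G\subset U$ and labels $a_i,b_j$ of its vertices, all unknown to the algorithm, satisfy:*

- *the variables $\tilde S_e$, $e\in E'(\mathcal G)$, are independent, with centered values and variances bounded by $V$;*
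- *$\mathbb E\tilde S_e$ is within $\zeta$ of $H_e(a_i,b_j)$ for every $e\in E'(\mathcal G)$;*
- *$|H_e(a_i,b_j)|\le\Delta$ for all but $\alpha|E|$ edges of $E'(\mathcal G)$.*

*Then, with probability at least $1-6q^3d\exp(-\xi^8d^{-2/p}D_{\min}/V)$, there are a listed family and a set $\mathcal G'\subset\mathcal G$ such that:*

*(a) $\mu(U\setminus U')\le3q^34^p\mu(U\setminus\mathcal G)$;*

*(b) $\mu(\mathcal G\setminus\mathcal G')\le(\alpha+\xi^3)/(4\tau)$, and $a_i\in\mathcal A_i$ for every row $i\in\mathcal G'$;*

*(c) $\bigcup_{a\in\mathcal A_i}H_e(a,b_j)$ has diameter at most $2\Delta+3\zeta$, for all but $338q^2\tau|E|$ edges of $E'(\mathcal G'\cap U')$.*

*Proof.* See Appendix B for Lemmas 6–9, and Appendix C for Lemma 10. ∎

### 3.2 Proof of Theorem 2

Suppose first that each edge comes with a threshold $t_e\in\{t_1,\dots,t_\ell\}$ and with the label $y_e=\operatorname{sign}(\bar X_e-t_e)$. Put
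$$
k=r+1,\qquad Q_e=\operatorname{diag}(1,\dots,1,-t_e)\in\mathbb R^{k\times k},\qquad\delta=\frac1{18k^2}.
$$
Append a coordinate equal to $1$ to each vector in (2), so that $\bar X_e-t_e=u_i^\top Q_ev_j$.

Fix a regular piece with arbitrary weights. Let $\mathbb E_w$ denote the weighted average over its edges. Isolated vertices play no role, and receive arbitrary parameters.

**Rescaling.** Given invertible $k\times k$ matrices $P_z$, one for each vertex, set
$$
a_i=P_i^{-1}u_i,\qquad b_j=P_j^{-1}v_j,\qquad B_e=P_i^\top Q_eP_j .
$$
The algorithm knows $B_e$, but not $a_i$ or $b_j$. Let $\bar a_i,\bar b_j,\bar B_e$ be these objects divided by their norms, and put $c_e=\bar a_i^\top\bar B_e\bar b_j$. Then $|c_e|\le1$ and $\operatorname{sign}c_e=y_e$.

Consider the potential
$$
\Phi=\mathbb E_w\log\big(\|a_i\|^2\|B_e\|^2\|b_j\|^2\big).
$$
By H2, $\Phi\ge-\log4$ for every choice of the $P_z$. When all the $P_z$ are the identity, $\Phi\le\log(k^3\gamma^4)$.

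Assume that $\mathbb E_wc_e^2\le\delta$. We show how to decrease $\Phi$ by $\log2$. Let
$$
\Sigma_i=\mathbb E_w\big[\bar B_e\bar b_j\bar b_j^\top\bar B_e^\top\,\big|\,i\big].
$$
After multiplication by the weighted degree of $i$, each entry of $\Sigma_i$ is a sum of $k^2$ terms $s[\phi,\psi]_i$. Here $\phi_e$ is a product of two entries of $\bar B_e$, and $\psi_j$ is a product of two coordinates of $\bar b_j$.

Guess these $k^4$ vectors by Lemma 5, with $\lambda=\delta/k^4$. Some guess gives matrices $\hat\Sigma_i$ with $\mathbb E_w\|\hat\Sigma_i-\Sigma_i\|\le\delta$. We project them on the positive semidefinite cone, which preserves this bound. Define
$$
A_i=\big(\mathrm{Id}+\delta^{-1}\hat\Sigma_i\big)^{-1},\qquad
A_j=\big(\mathrm{Id}+\delta^{-1}\mathbb E_w[\bar B_e^\top A_i\bar B_e\mid j]\big)^{-1},
$$
and replace each $P_z$ by $P_zA_z^{1/2}$.

For a positive semidefinite $\Sigma$, we have $\operatorname{tr}\big((\mathrm{Id}+\Sigma/\delta)^{-1}\Sigma\big)\le k\delta$. The three squared norms in $\Phi$ are therefore multiplied by factors whose averages satisfy
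$$
\begin{aligned}
\mathbb E_w\,\bar a_i^\top A_i^{-1}\bar a_i&\le1+\delta^{-1}\big(\mathbb E_wc_e^2+\delta\big)\le3,\\
\mathbb E_w\,\bar b_j^\top A_j^{-1}\bar b_j&=1+\delta^{-1}\mathbb E_w\operatorname{tr}(A_i\Sigma_i)\le1+k+\sqrt k\le3k,\\
\mathbb E_w\|A_i^{1/2}\bar B_eA_j^{1/2}\|^2&=\mathbb E_w\operatorname{tr}\big(A_j\,\mathbb E_w[\bar B_e^\top A_i\bar B_e\mid j]\big)\le k\delta .
\end{aligned}
$$
By Jensen's inequality, the change in $\Phi$ is at most $\log(9k^2\delta)=-\log2$.

Start from identity matrices and explore all guesses to depth $\lceil\log_2(8k^3\gamma^4)\rceil$. Because $\Phi$ is bounded below, some state that we visit has $\mathbb E_wc_e^2>\delta$. In that state, $\mathbb E_wy_ec_e=\mathbb E_w|c_e|>\delta$.

**A weak predictor.** In this state, the vectors $g_i=\mathbb E_w[y_e\bar B_e\bar b_j\mid i]$ satisfy $\mathbb E_w\|g_i\|>\delta$. With $k^2$ further uses of Lemma 5, guess $\hat g_i$ such that $\mathbb E_w\|\hat g_i-g_i\|\le\delta/4$.

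Let $\alpha_i$ be a unit vector in the direction of $\hat g_i$. Then $\alpha_i^\top g_i\ge\|g_i\|-2\|\hat g_i-g_i\|$, so
$$
\mathbb E_w\,y_e\,\alpha_i^\top\bar B_e\bar b_j\ge\delta/2 .
$$
The left side does not decrease if we replace $\bar b_j$ by a unit vector $\alpha_j$ in the direction of $\mathbb E_w[y_e\bar B_e^\top\alpha_i\mid j]$, which is computable.

For $x\in[-1,1]$, the average of $\operatorname{sign}(x-\rho)$ over $\rho\in[-1,1]$ equals $x$. Hence, for some $\rho$, the predictor
$$
F(e)=\operatorname{sign}\big(\alpha_i^\top\bar B_e\alpha_j-\rho\big) \tag{8}
$$
has $\mathbb E_wy_eF(e)\ge\delta/2$. The best $\rho$ is found by sorting. The algorithm does this in every state and for every guess, and keeps the predictor with the largest correlation. The number of cases is at most $\exp\{(2r)^{Cp}\log(2\gamma)\}$.

Now apply Lemma 4 with $\theta_0=1/2$. Use (8) on each piece, and predict $0$ at unassigned positions. For any weights, this gives a function $F$ of $(i,j,t)$ whose weighted correlation with the labels is at least $\chi=\delta/4$.

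**Boosting.** Following Freund and Schapire (1997), construct $F_1,F_2,\dots$ in turn, using the weights $w_e=\exp(-\chi y_e\sum_{l'<l}F_{l'}(e))$ for $F_l$. For $|x|\le1$ we have $e^{-\chi x}\le\cosh\chi-x\sinh\chi$. Each step thus multiplies the total weight by at most
$$
\cosh\chi-\chi\sinh\chi\le1-\chi^2/2 .
$$
After $T=\lceil2\chi^{-2}\log(2n)\rceil$ steps, the total weight is below $1$. Then $\operatorname{sign}\sum_lF_l$ predicts every label correctly.

Binary search determines $Y_e$ through $\lceil\log_2(\ell+1)\rceil$ comparisons with thresholds, repeating the last one if necessary. The thresholds and answers in this search can be read from $Y_e$. Train one boosted predictor for each stage, and define $\hat Y_{ij}$ by running the search with the predicted answers. Then $\hat Y_{\omega_e}=Y_e$ for all $e$, and the running time is as stated.

**From the sample to $\Pi$.** We use the following bound (Warren, 1968; Pollack and Roy, 1993): $s$ real polynomials of degree at most $8$ in $D$ variables have at most $(Cs)^D$ sign patterns in $\{-,0,+\}^s$.

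On a piece with vertex set $U$, the predictor (8) has $(k^2+k)|U|+1$ real parameters. Its value at $(i,j,t)$ is determined by the signs of
$$
\rho,\qquad\alpha_i^\top B_e\alpha_j,\qquad(\alpha_i^\top B_e\alpha_j)^2-\rho^2\|B_e\|^2 .
$$
These are polynomials of degree at most $8$ in the parameters, and there are at most $3d^2\ell$ of them. Counting also the choices of the sets $U_a$, there are at most $\exp\{Cr^2d^{1+\eta}\log(d\ell)\}$ possible weak predictors.

Hence $\hat Y$ lies in a fixed class $\mathcal H$ with $\log|\mathcal H|\le Cr^6d^{1+\eta}\log^3(nd\ell)$. A fixed member of $\mathcal H$ with error above $\varepsilon$ fits the whole sample with probability at most $e^{-n\varepsilon}$. A union bound with $\varepsilon=\log(d|\mathcal H|)/n$ completes the proof. ∎

### 3.3 Proof of Theorem 3

We use Assouad's method. Assume $m_1=M$, and let $\Pi$ be uniform on $[M]\times[r]$. Choose $x_0,x_1\in\Theta$ with $J(x_0,x_1)=rM/(2n)$. Draw the entries of the first $r$ columns independently and uniformly from $\{x_0,x_1\}$, and let the other columns repeat the first.

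Changing one of these $rM$ entries changes the law of the sample by Kullback-Leibler divergence at most $1/2$. By Pinsker's inequality, the change in total variation is at most $1/2$. Every test for that entry therefore errs with probability at least $1/4$.

Consider the test that picks whichever of $x_0,x_1$ is closer to $\hat X_{ij}$ in $J$. When it errs, Lemma 6(iii) gives $J(\hat X_{ij},\bar X_{ij})\ge rM/(8\kappa n)$. The $\Pi$-probability $Z$ of the set of entries where this inequality holds thus satisfies
$$
\tfrac14\le\mathbb EZ\le\tfrac18+\tfrac78\,\mathbb P\big(Z>\tfrac18\big).
$$
Hence $\mathbb P(Z>1/8)\ge1/7$ on average over $\bar X$, and so for at least one $\bar X$. ∎

## Appendix A. Proof of Lemma 4 and Lemma 5

**Lemma 4.** As long as the unassigned edges weigh more than $\theta_0w([n])$, we extract one more piece. The *density* of a nonempty vertex set $S$ is the weight of the unassigned edges inside $S$, divided by $|S|^{1+\eta}$.

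Start with $U$ equal to the set of all vertices, and let $E$ be the set of unassigned edges inside $U$. Define
$$
Tf(z)=D_z^{-1}\sum_{z'}\ \sum_{e\in E\text{ joining }z,z'}w_ef(z').
$$
This operator preserves nonnegativity, is self-adjoint on $L^2(\mu)$, and is similar to $N[1]$. It is a contraction on $L^\infty(\mu)$, hence also on $L^1(\mu)$ and $L^2(\mu)$.

For each $z\in U$, let $f_l=T^l(\mathbf 1_z/\mu(z))$. Examine all the level sets $\{f_l+f_{l+1}>s\}$, for $0\le l<p/2$ and $s>0$. If one of them is denser than $U$, replace $U$ by it and start again. Each replacement shrinks $U$, so there are at most $d$ of them.

When no replacement is possible, output $(U,E)$. Its density is at least $\theta_0w([n])/d^{1+\eta}$. Since the edge sets of the pieces are disjoint, both displayed bounds follow.

It remains to prove regularity. Fix $z$ and $l$, and put $c_l=\|f_l\|_{L^2(\mu)}^2$, $g=f_l+f_{l+1}$ and $S_s=\{g>s\}$. Since $\|g\|_{L^1(\mu)}\le2$ and $\|g\|_{L^2(\mu)}^2\le4c_l$,
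$$
\mu(S_s)\le\min(2/s,\ 4c_l/s^2). \tag{9}
$$
Since $S_s$ is not denser than $U$,
$$
\langle\mathbf 1_{S_s},T\mathbf 1_{S_s}\rangle_\mu=\frac{w(E(S_s))}{2w(E)}\le\frac12\Big(\frac{|S_s|}{|U|}\Big)^{1+\eta}\le2\mu(S_s)^{1+\eta}.
$$
For $s<t$, the quantity $\langle\mathbf 1_{S_s},T\mathbf 1_{S_t}\rangle_\mu$ is at most this bound, and also at most $\mu(S_t)$. Therefore
$$
\begin{aligned}
c_{l+1}=\langle f_{l+1},Tf_l\rangle_\mu&\le\tfrac12\langle g,Tg\rangle_\mu=\iint_{0<s<t}\langle\mathbf 1_{S_s},T\mathbf 1_{S_t}\rangle_\mu\,dt\,ds\\
&\le\int_0^\infty\!\!\int_0^\infty\min\big(2\mu(S_s)^{1+\eta},\ 4c_l/t^2\big)\,dt\,ds\\
&=2\sqrt{8c_l}\int_0^\infty\mu(S_s)^{(1+\eta)/2}\,ds .
\end{aligned}
$$
Split the last integral at $s=2c_l$ and use (9). It is at most $(8+2/\eta)c_l^{(1-\eta)/2}$, and $8+2/\eta\le6/\eta$. Hence
$$
c_{l+1}\le(34/\eta)\,c_l^{1-\eta/2}.
$$
Since $c_0\le2d$, the definition of $p$ gives
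$$
\log c_{p/2}\le\frac2\eta\log\frac{34}\eta+(1-\eta/2)^{p/2}\log(2d)\le\frac p2+1\le p .
$$
The trace of $T^p$ is the $\mu$-average of $c_{p/2}$ over the starting vertex $z$. Thus $\operatorname{tr}N[1]^p\le e^p$. Expanding the trace as a sum over closed walks shows that $\operatorname{tr}N[\phi]^p\le\|\phi\|_\infty^p\operatorname{tr}N[1]^p$. Since $p$ is even, the piece is regular. ∎

**Lemma 5.** At most $k=(160/\lambda)^p$ eigenvalues of $N[\phi]$ exceed $\lambda/8$ in absolute value. For $\|x\|\le1$, the vector $N[\phi]x$ is within $\lambda/8$ of its projection on the corresponding eigenvectors. This projection has norm at most $20$.

In the coordinates of these eigenvectors, take a grid of mesh $\lambda/(8\sqrt k)$ with coordinates in $[-20,20]$. It has at most $(C\sqrt k/\lambda)^k\le\exp\{(C/\lambda)^{2p}\}$ points, and one of its points $y$ satisfies $\|y-N[\phi]x\|\le\lambda/4$. List the vectors $\hat s_z=4w(E)\sqrt{\mu(z)}\,y_z$. The claim follows from (3) and the Cauchy-Schwarz inequality. ∎

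## Appendix B. Proof of Lemmas 6–9

**Lemma 6.** H1 states that $\sup_IG''\le\kappa\,o(I)/|I|$, which is (ii). Integrating over $I'$ gives the first part of (i). Multiplying that inequality by $o(I')/o(I)$ gives the second.

For (iii), let $I$ be the convex hull of the three points. It is covered by the interval between $x$ and $x'$ and the interval between $x'$ and $x''$. One of these, say $I'$, has $o(I')\ge o(I)/2$. By (i), $J(x,x'')\le J(I)\le4\kappa J(I')$. ∎

**Lemma 7.** Choose a basis $x_1,\dots,x_{r'}$ of the span of $\mathcal C-\mathcal C$ among the elements of $\mathcal C-\mathcal C$, with maximal volume. Fix $u_0\in\mathcal C$. By Cramer's rule, every $u\in\mathcal C$ has the form $u_0+\sum_lc_lx_l$ with $|c_l|\le1$.

Cut $[-1,1]$ into $2rk_0$ equal intervals, and group the points according to the intervals containing their coefficients. Within a group, corresponding coefficients differ by at most $1/(rk_0)$. The absolute value of a linear form at each $x_l$ is at most its oscillation on $\mathcal C$, which gives the bound. Repeat nonempty groups to reach the required number. ∎

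**Lemma 8.** Give each vertex $z$ a budget $\mu(z)$, and start with $U'=U$. While $B=W_{U'}$ has $\|B\|_{\sigma,p}>2\rho$, decrease the budget of each $z\in U'$ at the rate $(B^p)_{zz}\ge0$. When a budget reaches zero, delete that vertex and recompute $B$. The procedure stops after at most $|U|$ iterations.

In one iteration, let $P$ be the coordinate projection on $U'\setminus\mathcal G$, and let $P^\perp=\mathrm{Id}-P$. Then
$$
\|P^\perp BP^\perp\|_{\sigma,p}\le\rho<\|B\|_{\sigma,p}/2,\qquad B-P^\perp BP^\perp=PB+P^\perp BP .
$$
It follows that $\|PB\|_{\sigma,p}\ge\|B\|_{\sigma,p}/4$.

Let $(x_l)$ be an orthonormal basis of the range of $P$ that diagonalizes $PB^2P$. By Jensen's inequality,
$$
4^{-p}\operatorname{tr}B^p\le\|PB\|_{\sigma,p}^p=\sum_l\langle x_l,B^2x_l\rangle^{p/2}\le\sum_l\langle x_l,B^px_l\rangle=\sum_{z\in U'\setminus\mathcal G}(B^p)_{zz}.
$$
So at least a fraction $4^{-p}$ of all spending is charged to $U\setminus\mathcal G$. Total spending is therefore at most $4^p\mu(U\setminus\mathcal G)$. It is also at least the measure of the deleted set. ∎

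**Lemma 9.** We use the matrix Bernstein inequality (Tropp, 2012, Theorem 1.4). For independent centered symmetric matrices $Z_e$ of size at most $d$, with $\|Z_e\|_{\sigma,\infty}\le R$ and $\|\sum_e\mathbb EZ_e^2\|_{\sigma,\infty}\le v$, it gives
$$
\mathbb P\Big(\big\|\textstyle\sum_eZ_e\big\|_{\sigma,\infty}>\nu\Big)\le2d\exp\Big(-\frac{\nu^2/2}{v+R\nu/3}\Big).
$$
Let $Z_e$ be the contribution of the edge $e$ to $N[\phi]$. Its norm is at most $V/D_{\min}$. The matrix $\sum_e\mathbb EZ_e^2$ is diagonal, with entries at most $V/D_{\min}$, because each vertex $z$ has degree at most $D_z$. Take $R=v=V/D_{\min}$. ∎

## Appendix C. Proof of Lemma 10

**The tests.** Let $\iota_e(a,a',b)$ be the indicator of the inequality
$$
\max H_e(a,b)+3\zeta\le\min H_e(a',b).
$$
Define the following functions of $e\in E'$, extended by zero to $E$:
$$
\begin{aligned}
\phi_e^{a}(b)&=\mathbf 1\{|H_e(a,b)|>\Delta\},\\
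\phi_e^{+,a,a'}(b)&=\iota_e(a,a',b)\,\big(\tilde S_e-\max H_e(a,b)-\zeta\big),\\
\phi_e^{-,a,a'}(b)&=\iota_e(a,a',b)\,\big(\min H_e(a',b)-\zeta-\tilde S_e\big).
\end{aligned}
$$
There are at most $3q^2$ superscripts, denoted by $\star$, and at most $3q^3$ functions in all. On $E'(\mathcal G)$, their expectations $\bar\phi$ are bounded by $2$ in absolute value, and satisfy
$$
\bar\phi_e^{+,a_i,a'}(b_j)\le0,\qquad\bar\phi_e^{-,a,a_i}(b_j)\le0,\qquad\bar\phi_e^{+,a,a'}(b)+\bar\phi_e^{-,a,a'}(b)\ge\zeta\,\iota_e(a,a',b). \tag{10}
$$

**Filtering.** Apply Lemma 9 with $\nu=\xi^3d^{-1/p}/(24q^3)$, noting that $\nu^2/3\ge\xi^8d^{-2/p}$. With the stated probability, all the functions satisfy
$$
\|N[\phi-\bar\phi]_{\mathcal G}\|_{\sigma,\infty}\le\nu. \tag{11}
$$
Regularity then gives $\|N[\phi]_{\mathcal G}\|_{\sigma,p}\le6+d^{1/p}\nu\le7$.

Run the filter at level $7$ on each matrix $N[\phi]$, and let $U'$ be the intersection of the surviving sets. Lemma 8 gives (a). It also gives $\|N[\phi\,\mathbf 1_{E(U')}]\|_{\sigma,p}\le14$ for every $\phi$.

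**Guessing.** For a row $i\in\mathcal G\cap U'$, let
$$
T_i^\star=\sum_{e\in E'(\mathcal G\cap U'),\ e\ni i}\bar\phi_e^\star(b_j).
$$
Let $\psi^b$ be the indicator of the columns $j\in\mathcal G$ with $b_j=b$. Guess every vector $s[\phi^\star(b)\mathbf 1_{E(U')},\psi^b]$ by Lemma 5, with $\lambda=\xi^3/(6q^3)$. Sum the guesses over $b$ to obtain $\hat T^\star$. The number of combined guesses, and the time needed to list them, are at most $\exp(\xi^{-Cp})$.

For an accurate guess, each of the at most $3q^3$ vectors contributes an $\ell_1$ error of at most $\lambda|E|$. By (3) and (11), its noise contributes at most $4\nu|E|\le\lambda|E|$ on the rows of $\mathcal G\cap U'$. This holds although $U'$ depends on the noise, because (11) passes to every principal submatrix. Hence
$$
\sum_{i\in\mathcal G\cap U'}\mathrm{err}_i\le\xi^3|E|,\qquad\text{where}\quad\mathrm{err}_i:=\sum_\star|\hat T_i^\star-T_i^\star| .
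$$

**Elimination.** A label $a$ *passes* at a row $i\in U'$ if $\hat T_i^a$, $\hat T_i^{+,a,a'}$ and $\hat T_i^{-,a',a}$ are all at most $\tau D_i$, for every $a'$. Let $\mathcal A_i$ be the set of passing labels. If there are none, or if $i\notin U'$, let $\mathcal A_i=[q]$. Obtain $\mathcal G'$ from $\mathcal G$ by removing the rows of $U'$ whose label $a_i$ does not pass.

By the first two inequalities in (10), a removed row satisfies $\tau D_i<\mathrm{err}_i+T_i^{a_i}$. By assumption, $\sum_iT_i^{a_i}\le\alpha|E|$. Summing over the removed rows gives
$$
4\tau|E|\,\mu(\mathcal G\setminus\mathcal G')\le(\xi^3+\alpha)|E|,
$$
which proves (b).

Finally, let $i\in\mathcal G'\cap U'$, so that every label in $\mathcal A_i$ passes. Suppose that $\bigcup_{a\in\mathcal A_i}H_e(a,b_j)$ has diameter above $2\Delta+3\zeta$. Then either one of these intervals is longer than $\Delta$, or $\iota_e(a,a',b_j)=1$ for some $a,a'\in\mathcal A_i$. By the last inequality in (10), the number of such edges of $E'(\mathcal G'\cap U')$ at $i$ is at most
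$$
\sum_{a\in\mathcal A_i}T_i^a+\zeta^{-1}\sum_{a,a'\in\mathcal A_i}\big(T_i^{+,a,a'}+T_i^{-,a,a'}\big)\le26\big(3q^2\tau D_i+\mathrm{err}_i\big).
$$
Since $\sum_iD_i\le4|E|$, the total is at most $26(12q^2\tau+\xi^3)|E|\le338q^2\tau|E|$. This proves (c). ∎
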